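\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Gradient systems with nonlinear or vanishing damping]{The convergence threshold for Nesterov's equation and for convex gradient systems with nonlinear damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dampings $\alpha t^{-\theta}|u'|^{r-1}u'$ for which every solution of every second order convex gradient system converges weakly to a minimizer. In particular, for each $1<\alpha<3$, Nesterov's equation and Nesterov's algorithm fail to converge for some smooth convex function on the plane.
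\end{abstract}

\maketitle

\section{Introduction and Statement of the results}

Let $\cH$ be a real Hilbert space, with scalar product $\langle\cdot,\cdot\rangle$ and norm $|\cdot|$. Let $F\in C^1(\cH)$ be convex and bounded below, with $\nabla F$ Lipschitz on bounded sets. We are interested in the damped system
\begin{equation}\label{system}
u''+\frac{\alpha}{t^{\theta}}\,|u'|^{r-1}u'+\nabla F(u)=0,\qquad t\geq t_0>0,
\end{equation}
where $\alpha>0$, $r\geq1$ and $\theta\geq0$. We normalize $F$ by $\inf F=0$. The energy
\[
E(t)=\tfrac12|u'(t)|^2+F(u(t))
\]
of a solution obeys
\begin{equation}\label{energy}
E'(t)=-\alpha t^{-\theta}|u'(t)|^{r+1}.
\end{equation}
Hence $u'$ is bounded, and any Cauchy data at $t_0$ give a unique solution in $C^2([t_0,\infty),\cH)$. Our question is whether $u(t)$ converges to a minimizer of $F$ as $t\to\infty$.

We first recall what is known for linear damping, $r=1$, when $F$ has a minimizer. Alvarez \cite{Al} proved weak convergence for $\theta=0$. The range $0<\theta<1$ was treated by Cabot and Frankel \cite{CF} and by May \cite{M1}. The case that has received the most attention is
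\begin{equation}\label{nesterov}
u''+\frac{\alpha}{t}\,u'+\nabla F(u)=0 .
\end{equation}
Su, Boyd and Cand\`es \cite{SBC} identified it as the continuous limit of the accelerated gradient method
\begin{equation}\label{algo}
y_k=x_k+\frac{k-1}{k+\alpha-1}(x_k-x_{k-1}),\qquad x_{k+1}=y_k-h\nabla F(y_k),\qquad k\geq1,
\end{equation}
which for $\alpha=3$ goes back to Nesterov \cite{N}. For $\alpha>3$, convergence is due to Chambolle and Dossal \cite{CD} for \eqref{algo}, and to Attouch, Chbani, Peypouquet and Redont \cite{ACPR} and May \cite{M2} for \eqref{nesterov}. The value $\alpha=3$ was settled in 2025 by Jang and Ryu \cite{JR} and by Bo\c{t}, Fadili and Nguyen \cite{BFN}. In the other direction, Cabot, Engler and Gadat \cite{CEG} showed that convergence can fail when $\alpha\leq1$, and that it holds for $\alpha>1$ for a class of potentials on the line. For $\alpha<3$ one has $F(u(t))=O(t^{-2\alpha/3})$, and similarly for \eqref{algo}; see \cite{ACR,AAD1,AAD2}. Convergence of the solutions for $1<\alpha<3$ is not decided in \cite{ACR,JR} and, as far as we know, has remained open.

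For nonlinear damping the results we know concern $\theta=0$. On the line, bounded solutions converge if $r<2$ and need not converge if $r=2$. This is due to Haraux; see \cite{HJ}. In higher dimension, convergence has been obtained under strong convexity or under a \L ojasiewicz inequality whose exponent is tied to $r$; see Chergui \cite{Ch} and Attouch, Bo\c{t} and Csetnek \cite{ABC}. The latter authors propose \eqref{system} with $\theta=0$ as an autonomous substitute for \eqref{nesterov}. For a general convex $F$ we know of no convergence theorem for any $r>1$.

We work under the following assumption.

\begin{description}
\item[Hyp A] $F\in C^1(\cH)$ is convex and nonnegative, $\nabla F$ is Lipschitz on bounded sets, and $\{F=0\}\neq\emptyset$.
\end{description}

\begin{definition}
The triple $(r,\theta,\alpha)$ has the convergence property if, for every $\cH$ and every $F$ satisfying Hyp A, each solution of \eqref{system} converges weakly to a minimizer of $F$.
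\end{definition}

A function $F$ is called coercive if $F(x)\to\infty$ as $|x|\to\infty$. We write $s_\pm=\max(\pm s,0)$. Our first result requires neither coercivity nor any condition near the minimizers.

\begin{theorem}\label{thm1}
Let $F$ satisfy Hyp A and let $u$ solve \eqref{system}.
\begin{enumerate}
\item If $r+\theta<2$, then $u(t)$ converges weakly to a minimizer of $F$, and
\[
\int_{t_0}^\infty t^{r+\theta-1}E(t)\,dt<\infty,\qquad E(t)=o\big(t^{-r-\theta}\big).
\]
\item If $r=2$ and $\theta=0$, then $E(t)=O(t^{-2}\ln^3t)$. If moreover $u$ is bounded, for instance if $F$ is coercive, then $E(t)=O(t^{-2})$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The exponent $r+\theta$ is optimal. For small $\nu>0$, take an even convex $F$ on $\R$ such that
\[
F'(x)=\alpha\nu^rx^{r+(r+\theta)/\nu}-\nu(\nu+1)x^{1+2/\nu}\quad\text{for small }x\geq0 .
\]
Then $u=t^{-\nu}$ is a solution for large $t$, and $F(u(t))$ is of order $t^{-r-\theta-(r+1)\nu}$.
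\item By the second part, quadratic friction reaches Nesterov's rate $t^{-2}$ for every coercive convex $F$. Maier, Castera and Ochs \cite{MCO} obtained the rate $t^{-2+\delta}$, for all $\delta>0$, with another autonomous damping, which uses the value of $\min F$.
\end{enumerate}
\end{remark}

For $r>1$, the condition $r+\theta<2$ says exactly that the solutions with $F=0$ travel a finite distance. For \eqref{nesterov} the same test gives $\alpha>1$. The next theorem shows that this is not the right threshold.

\begin{theorem}\label{thm2}
Let $1<\alpha<3$ and $L>0$. There is a convex and coercive $F\in C^\infty(\R^2)$, with $L$-Lipschitz gradient, such that the solution of \eqref{nesterov} with $u(0)=u'(0)=0$ has no limit as $t\to\infty$.
\end{theorem}

The same happens for the algorithm, however small the step is.

\begin{theorem}\label{thm3}
Let $1<\alpha<3$, $h>0$ and $L>0$. There is a convex and coercive $F\in C^\infty(\R^2)$, with $L$-Lipschitz gradient, such that the sequence \eqref{algo} with $x_0=x_1=0$ has no limit.
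\end{theorem}

Together with the known cases, Theorems \ref{thm1} and \ref{thm2} give a complete classification.

\begin{corollary}\label{cor}
The triple $(r,\theta,\alpha)$ has the convergence property if and only if
\[
r+\theta<2,\qquad\text{or}\qquad r=\theta=1\ \text{ and }\ \alpha\geq3 .
\]
\end{corollary}

The obstacle in all these questions is that the energy says nothing about the distance from $u$ to a given minimizer $z$. Daoulatli \cite{D} met the same obstacle for the wave equation with nonlinear damping in an exterior domain, where the energy does not bound the $L^2$ norm. He proved weighted integrability of the energy by means of a functional $X(t)$. It combines the weighted energy with a cross term and with a term in $|u|^{r+1}$, which compensates the action of the damping on the cross term. We take over this idea, in the form
\[
X(t)=\tfrac14t^{\gamma}E+t^{\gamma-1}\langle u-z,u'\rangle+k\,t^{\gamma-r-\theta}|u-z|^{r+1}.
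\]
In \cite{D} the last weight has to decrease. We work at the endpoint $\gamma=r+\theta$, where it is constant. This leaves an error at the times when $u$ moves away from $z$, and we control that error by a second estimate, with the weight $E^{-1/2}$.

For Theorem \ref{thm2} we use the first two terms of such a functional to bound the energy from \emph{below}. In a V-shaped valley the transverse oscillation keeps an amplitude of order $t^{-2\alpha/3}$. We give the valley a longitudinal slope $\eta$, and cut it off at level zero, which creates a flat bottom of width of order $\eta$. The slope moves the solution by a unit distance in a time of order $\eta^{-1/2}$. At that time the amplitude is of order $\eta^{\alpha/3}$, so for $\alpha<3$ the solution has hardly felt the flat bottom. We then bring the solution to rest and repeat the process on a slower time scale.

For $r=1$, weighted functionals of this type are the usual tool for \eqref{nesterov}; see \cite{SBC,ACPR,ACR}. The sharpness of the rate $t^{-2\alpha/3}$ for $F(x)=|x|$ is proved in \cite{AAD1}. Smooth convex counterexamples for other methods were built scale by scale, in a different way, by Bolte and Pauwels \cite{BP}.

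Section 2 contains the estimate with weight $E^{-1/2}$. Theorem \ref{thm1} is proved in Section 3, Theorem \ref{thm2} and Corollary \ref{cor} in Section 4, and Theorem \ref{thm3} in Section 5.

\section{Weighted estimate for the outgoing motion}

In this section and the next one, $F$ satisfies Hyp A, $u$ solves \eqref{system} and $F(z)=0$. If $E$ vanishes at some time, then $u$ is constant from that time on. We therefore assume $E>0$. Set
\[
v=|u'|,\qquad \rho=|u-z|,\qquad J=\langle u-z,u'\rangle .
\]
The function $\rho$ is Lipschitz. Almost everywhere we have $|\rho'|\leq v\leq\sqrt{2E}$ and $J=\rho\rho'$. By convexity $\langle\nabla F(u),u-z\rangle\geq F(u)=E-v^2/2$, so that
\begin{equation}\label{virial}
J'+\alpha t^{-\theta}v^{r-1}J+E\leq\tfrac32v^2 .
\end{equation}

\begin{proposition}\label{outgoing}
There is $C=C(r,\alpha)$ such that, for $t_0\leq t_1\leq t$,
\begin{equation}\label{out}
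\int_{t_1}^t(\rho')_+\,ds\leq4\rho(t_1)+C\int_{t_1}^ts^{\theta}E^{-r/2}\,|E'|\,ds .
\end{equation}
\end{proposition}

\begin{proof}
The function $Q=E^{-1/2}J_+$ is locally Lipschitz, and $0\leq Q\leq\sqrt2\,\rho$. On the set $\{J>0\}$, \eqref{energy} and \eqref{virial} give
\[
Q'\leq E^{-1/2}\Big(\frac32v^2-E\Big)-\alpha t^{-\theta}v^{r-1}\Big(1-\frac{v^2}{2E}\Big)Q
\leq E^{1/2}\Big(\frac{3v^2}{2E}-1\Big).
\]
On $\{J\leq0\}$ we have $Q'=0$ almost everywhere. Since $r\geq1$, there is $C$ such that $\frac32\omega^2\leq\frac12+C\omega^{r+1}$ for all $\omega\geq0$. Taking $\omega=vE^{-1/2}$, we get almost everywhere
\[
Q'+\tfrac12E^{1/2}\mathbf 1_{\{J>0\}}\leq Cv^{r+1}E^{-r/2}=\frac C\alpha\,t^\theta E^{-r/2}|E'| .
\]
Finally $(\rho')_+\leq\sqrt{2E}\,\mathbf 1_{\{J>0\}}$ almost everywhere, and \eqref{out} follows by integration.
\end{proof}

\section{Proof of Theorem 1}

\subsection{Preliminary results}

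Here $\gamma=r+\theta<2$. We fix $t_1\geq\max(t_0,1)$ so large that $16\,t_1^{\gamma-2}\leq\alpha$.

\begin{lemma}\label{lemmaX}
Let $k=8^{r-1}\alpha/(r+1)$ and
\[
X(t)=\tfrac14t^\gamma E+t^{\gamma-1}J+k\rho^{r+1}.
\]
For almost every $t\geq t_1$ we have
\begin{equation}\label{Xprime}
X'+\tfrac12t^{\gamma-1}E\leq8^{r-1}\alpha\,\rho^r(\rho')_++2t^{\gamma-3}(1+\rho^2).
\end{equation}
Moreover $X\geq\frac18t^\gamma E-4\rho^2$ on $[t_1,\infty)$.
\end{lemma}

\begin{proof}
Put $D=t^rv^{r+1}$. From \eqref{energy} and \eqref{virial},
\begin{align*}
X'\leq{}&\Big(\frac\gamma4-1\Big)t^{\gamma-1}E-\frac\alpha4D+\frac32t^{\gamma-1}v^2+(\gamma-1)t^{\gamma-2}J\\
&-\alpha(tv)^{r-1}J+8^{r-1}\alpha\,\rho^r\rho' .
\end{align*}
The first term is at most $-\frac12t^{\gamma-1}E$. As $0\leq\gamma-1<1$,
\[
(\gamma-1)t^{\gamma-2}J\leq\tfrac12t^{\gamma-1}v^2+\tfrac12t^{\gamma-3}\rho^2 .
\]
The inequality $(tv)^2\leq1+(tv)^{r+1}$ and the choice of $t_1$ give
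\[
2t^{\gamma-1}v^2\leq2t^{\gamma-3}+2t^{\gamma-2}D\leq2t^{\gamma-3}+\frac\alpha8D .
\]
Separating the cases $tv\geq8\rho$ and $tv<8\rho$, and using $(\rho')_-\leq v$ in the first one, we find
\[
-\alpha(tv)^{r-1}J\leq\alpha(tv)^{r-1}\rho\,(\rho')_-\leq\frac\alpha8D+8^{r-1}\alpha\,\rho^r(\rho')_- .
\]
Since $\rho'+(\rho')_-=(\rho')_+$, these bounds add up to \eqref{Xprime}. The lower bound for $X$ follows from
\begin{equation}\label{cross}
t^{\gamma-1}|J|\leq t^{\gamma-1}\rho\sqrt{2E}\leq\tfrac18t^\gamma E+4t^{\gamma-2}\rho^2 ,
\end{equation}
which holds for any real $\gamma$.
\end{proof}

\subsection{Proof of Theorem 1}

The constants below may depend on $u$ and $z$, but not on $t$.

(1) Define
\[
N(t)=1+\rho(t_1)+\int_{t_1}^t(\rho')_+\,ds .
\]
This function is nondecreasing, and $1+\rho\leq N$. We integrate \eqref{Xprime}. Since $t^{\gamma-3}$ is integrable at infinity and $N^2\leq N^{r+1}$, we obtain
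\begin{equation}\label{EN}
t^\gamma E(t)+\int_{t_1}^ts^{\gamma-1}E\,ds\leq CN(t)^{r+1},\qquad t\geq t_1 .
\end{equation}
In particular $s^\theta\leq CN(t)^{(r+1)\theta/\gamma}E(s)^{-\theta/\gamma}$ for $t_1\leq s\leq t$. Inserting this in \eqref{out} gives
\[
N(t)\leq C+CN(t)^{(r+1)\theta/\gamma}\int_0^{E(t_1)}\sigma^{-\frac r2-\frac\theta\gamma}\,d\sigma .
\]
The integral is finite, because $\frac r2+\frac\theta\gamma<\frac r\gamma+\frac\theta\gamma=1$. Also $(r+1)\theta<\gamma$, because $\theta<1$. Therefore $N$ is bounded.

By \eqref{EN}, the function $t^{\gamma-1}E$ is integrable. As $E$ is nonincreasing,
\[
t^\gamma E(t)\leq C\int_{t/2}^ts^{\gamma-1}E\,ds\longrightarrow0 .
\]

We finish with Opial's argument \cite{O}. Since $(\rho')_+$ is integrable, $|u(t)-z|$ has a finite limit for each minimizer $z$. Thus $u$ is bounded. Its weak sequential cluster points are minimizers, because $F(u(t))\to0$ and $F$ is weakly lower semicontinuous. Let $z$ and $\tilde z$ be two of them. Then $|u-z|^2-|u-\tilde z|^2$ converges, hence so does $\langle u,z-\tilde z\rangle$. This forces $\langle z,z-\tilde z\rangle=\langle\tilde z,z-\tilde z\rangle$, that is, $z=\tilde z$.

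(2) Take $t_1=\max(t_0,2)$ and $X=\frac14t^3E+t^2J$. By \eqref{energy}, \eqref{virial} and Young's inequality,
\[
X'\leq-\frac\alpha4(tv)^3+\frac32(tv)^2+\alpha(tv)^2\rho+2(tv)\rho\leq C(1+\rho^3).
\]
Let $M(t)=1+\max_{[t_1,t]}\rho$. Integrating and using \eqref{cross} with $\gamma=3$, we get $t^2E(t)\leq CM(t)^3$. This settles the case of bounded $u$. In general, \eqref{out} gives $M(t)\leq C+C\ln(E(t_1)/E(t))$. So at each time either $E(t)\leq t^{-2}$ or $M(t)\leq C\ln t$, and in both cases $E(t)\leq Ct^{-2}\ln^3t$. \qed

\section{Proof of Theorem 2}

\subsection{Preliminary results}

We fix $1<\alpha<3$ and put $\lambda=\alpha-1\in(0,2)$. We also fix a convex $\psi\in C^\infty(\R)$ with
\[
\psi=0\ \text{on }(-\infty,0],\qquad\psi>0\ \text{on }(0,\infty),\qquad\psi'=1\ \text{on }[1,\infty).
\]
Then $0\leq\psi'\leq1$ and $s-1\leq\psi(s)\leq s_+$.

Let $\cF$ be the set of nonnegative convex functions in $C^\infty(\R^2)$ whose derivatives of each order $\geq1$ are bounded. For $F\in\cF$, let $Z(F)$ be the interior of $\{F=0\}$. This is an open convex set, and $Z(F+\eps^2G)=Z(F)\cap Z(G)$ for all $\eps>0$.

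For $F\in\cF$ and $a\in\R^2$, we denote by $u_{F,a}$ the solution of \eqref{nesterov} that starts from rest at $a$ at time $0$. It is the unique solution of
\begin{equation}\label{volterra}
u(0)=a,\qquad u'(t)=-\int_0^t(s/t)^\alpha\,\nabla F(u(s))\,ds ,
\end{equation}
which is solved by Picard iteration. It belongs to $C^2([0,\infty))$, and it satisfies $|u'(t)|\leq t\|\nabla F\|_\infty$ and $F(u(t))\leq F(a)$. By Gronwall's lemma, for every $T>0$,
\begin{equation}\label{continuity}
\nabla F_j\to\nabla F\ \text{uniformly}\quad\Longrightarrow\quad u_{F_j,a}\to u_{F,a}\ \text{in }C^1([0,T]).
\end{equation}

To a solution $u$ of \eqref{nesterov} we attach its \emph{target} $p=u+tu'/\lambda$. The equation becomes
\begin{equation}\label{pprime}
p'=-\frac t\lambda\nabla F(u),
\end{equation}
and for $0<t_1\leq t$ we have
\begin{equation}\label{average}
u(t)=\Big(\frac{t_1}t\Big)^\lambda u(t_1)+\frac{\lambda}{t^{\lambda}}\int_{t_1}^ts^{\lambda-1}p(s)\,ds .
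\end{equation}
So $u(t)$ is an average of $u(t_1)$ and of the values of $p$ on $[t_1,t]$. In particular, if a component of $p$ has a limit, finite or not, then the same component of $u$ has that limit. If $Y=u_{G,a}$ has target $P$, then $u_{\eps^2G,a}$ and its target are
\[
Y_\eps(t)=Y(\eps t),\qquad P_\eps(t)=P(\eps t).
\]

\begin{definition}
\begin{enumerate}
\item The solution $u=u_{F,a}$ stops at $b$ if there is $T>0$ with $u(T)\in Z(F)$ and $p(T)=b\in Z(F)$.
\item A bar is a closed horizontal segment of length $2$. A point is well placed in an open set $U$ if it lies on a bar contained in $U$.
\end{enumerate}
\end{definition}

If $u$ stops at $b$, then uniqueness and the convexity of $Z(F)$ give $p(t)=b$ and $u(t)=b+(T/t)^\lambda(u(T)-b)$ for $t\geq T$. The well placed points of $U$ form an open set, because small translates of a bar in $U$ remain in $U$.

The first lemma is the heart of the construction. A solution that starts from rest arbitrarily close to a minimizer can travel a unit distance. We denote the coordinates in $\R^2$ by $(q,w)$.

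\begin{lemma}\label{excursion}
Let $0<\delta<1$ and
\[
W(q,w)=\eta\,\psi\Big(\frac w\eta-q-2\Big)+\eta\,\psi\Big(-\frac w\eta-q-2\Big).
\]
Write $u_{W,(0,\delta)}=(q,w)$. If $\eta>0$ is small enough, there is $T_*>0$ such that $q(T_*)=1$, and $0\leq q\leq1$, $|w|\leq2\delta$ on $[0,T_*]$.
\end{lemma}

\begin{proof}
Assume $\eta\leq\delta/6$. The positive constants $c$, $C$ depend only on $\alpha$ and $\delta$. We have $W\in\cF$ and $W_q\leq0$, so $q'\geq0$ by \eqref{volterra}. In the strip $0\leq q\leq1$, at most one of the two terms of $W$ is nonzero, and $W(q,0)=0$. Hence, in this strip,
\begin{equation}\label{W}
|W_w|\leq1,\qquad W_q=-\eta|W_w|,\qquad|w|-4\eta\leq W\leq wW_w\leq|w| .
\end{equation}
Since $E\leq W(0,\delta)\leq\delta$, we have $|w|\leq2\delta$ as long as $q\leq1$. It remains to show that $q$ reaches $1$.

Suppose that $q<1$ for all $t$. By \eqref{pprime} and \eqref{W}, the first component of $p$ starts at $0$ and has derivative $\eta t|W_w|/\lambda$. Its limit equals that of $q$, so
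\begin{equation}\label{budget}
\eta\int_0^\infty t\,|W_w|\,dt\leq\lambda .
\end{equation}
From $q''\leq\eta$ and $q'\geq0$ we also get $(q')^2\leq2\eta q\leq2\eta$.

Set $\beta=2\alpha/3<2$ and
\[
H=E+6\eta,\qquad X(t)=t^\beta H+\beta t^{\beta-1}ww' .
\]
We have $|w|\leq H\leq2$ and $|w'|\leq2$. Thus $|ww'|\leq2H$, and
\[
\tfrac12t^\beta H\leq X\leq\tfrac32t^\beta H\qquad\text{for }t\geq8 .
\]
The equation gives
\begin{equation}\label{ww}
H'=-\frac\alpha t\big((q')^2+(w')^2\big),\qquad(ww')'=(w')^2-\frac\alpha tww'-wW_w .
\end{equation}
As $\alpha=3\beta/2$, the terms in $(w')^2$ cancel in $X'$, and
\[
X'=\beta t^{\beta-1}\big[W-wW_w+6\eta-(q')^2\big]+\beta(\beta-1-\alpha)t^{\beta-2}ww' .
\]
The bracket lies in $[0,6\eta]$, by \eqref{W} and the bound on $q'$. Therefore
\begin{equation}\label{twosided}
-Ct^{-2}X\leq X'\leq Ct^{-2}X+C\eta t^{\beta-1}\qquad\text{for }t\geq8 .
\end{equation}
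Next, $|w'|\leq t$ implies $H(\sqrt\delta)\geq w(\sqrt\delta)\geq\delta/2$, and $t^{2\alpha}H$ is nondecreasing by \eqref{ww}. So $c\leq X(8)\leq C$, and \eqref{twosided} yields
\[
c\,t^{-\beta}\leq H(t)\leq C(t^{-\beta}+\eta)\qquad\text{for }t\geq8 .
\]

Because $\beta<2$, we can fix $\mu$ with $1/2<\mu<1/\beta$. Let $T=\eta^{-\mu}$. Then $\eta T^\beta\to0$ and $\eta T^2\to\infty$ as $\eta\to0$. For small $\eta$ we thus have $cT^{-\beta}\leq H\leq CT^{-\beta}$ on $[T,2T]$. By \eqref{W} and \eqref{ww},
\[
2H=(w')^2+(q')^2+2W+12\eta\leq(ww')'+\frac\alpha tww'+3H|W_w|+14\eta .
\]
We integrate over $[T,2T]$ and multiply by $T^\beta$. This gives
\[
cT\leq C+C\int_T^{2T}|W_w|\,dt+14\,\eta T^{\beta+1}.
\]
Hence $\int_T^{2T}|W_w|\,dt\geq cT$ for small $\eta$. Now \eqref{budget} gives $c\,\eta T^2\leq\lambda$, which is false for small $\eta$.
\end{proof}

We do not follow the solution after the time $T_*$. Instead we use a general fact. Its proof combines a classical argument for gradient flows whose set of minimizers has an interior point \cite{Br} with the functional of \cite{SBC}. Compare the flatness condition of \cite{ADR}.

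\begin{lemma}\label{flat}
Let $F\in\cF$ be coercive, with $Z(F)\neq\emptyset$.
\begin{enumerate}
\item For every compact $K\subset Z(F)$ there are $m,c_0>0$ such that
\begin{equation}\label{flatineq}
2F(x)-\lambda\langle\nabla F(x),x-z\rangle\leq-c_0|\nabla F(x)|\quad\text{if }z\in K,\ F(x)\leq m .
\end{equation}
\item For $u=u_{F,a}$, the functions $u$ and $p$ converge to the same point of $\{F=0\}$, and $t^2E(t)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $\sigma>0$ such that $F$ vanishes on the closed $\sigma$-neighborhood of $K$. By convexity, $\langle\nabla F(x),x-z-\sigma e\rangle\geq0$ for $z\in K$ and every unit vector $e$. Thus $\langle\nabla F(x),x-z\rangle\geq\sigma|\nabla F(x)|$. Convexity also gives $F(x)\leq|\nabla F(x)|\operatorname{dist}(x,\{F=0\})$. By coercivity, this distance is at most $\lambda\sigma/4$ on $\{F\leq m\}$ if $m$ is small. We obtain \eqref{flatineq} with $c_0=\lambda\sigma/2$.

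(2) Fix $z\in Z(F)$. The functions $u$, $u'$ and $J=\langle u-z,u'\rangle$ are bounded, and $|u'|^2/t$ is integrable by \eqref{energy}. Dividing \eqref{virial} by $t$ and integrating by parts, we get $\int_1^\infty E\,dt/t<\infty$. So $E\to0$.

By \eqref{pprime},
\begin{equation}\label{SBCid}
\frac d{dt}\Big(t^2F(u)+\frac{\lambda^2}2|p-z|^2\Big)=t\big[2F(u)-\lambda\langle\nabla F(u),u-z\rangle\big].
\end{equation}
For large $t$ the right side is at most $-c_0t|\nabla F(u)|=-c_0\lambda|p'|$. Hence $p'$ is integrable and $p$ converges. By \eqref{average}, $u$ has the same limit, so $tu'\to0$. Finally $E(t)=\alpha\int_t^\infty|u'|^2\,ds/s=o(t^{-2})$.
\end{proof}

The limit may lie on the boundary of $\{F=0\}$. A small perturbation moves it to a well placed point.

\begin{lemma}\label{parking}
Let $F\in\cF$ be coercive, let $S\subset Z(F)$ be a bar, and let $a\in\R^2$. There is $G\in\cF$ such that, for all small $\eps>0$, the solution $u_{F+\eps^2G,a}$ stops at a point that is well placed in $Z(F)\cap Z(G)$.
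\end{lemma}

\begin{proof}
Let $u=u_{F,a}$, and let $u_\infty$ be the common limit of $u$ and its target $p$. If $u_\infty\in S$, take $G=0$. Otherwise let $b$ be the point of $S$ nearest to $u_\infty$, and put $e=(b-u_\infty)/|b-u_\infty|$.

\emph{Choice of $G$.} Let $\xi$ solve
\[
\xi''+\frac\alpha t\xi'=\psi'(2-\xi),\qquad\xi(0)=\xi'(0)=0 .
\]
Both $\xi$ and its target $\hat\xi=\xi+t\xi'/\lambda$ are nondecreasing. As long as $\xi\leq1$ we have $\xi=t^2/(2\alpha+2)$, so $\hat\xi=1+2/\lambda>2$ when $\xi=1$. By \eqref{average} there is $T$ with $\xi(T)>2$. On $[T,\infty)$ the function $\hat\xi$ equals a constant $\ell>2$, and $0\leq\xi\leq\hat\xi\leq\ell$ everywhere. Put
\[
\nu=\frac{|b-u_\infty|}{\ell},\qquad G(x)=\nu^2\,\psi\Big(2-\frac{\langle x-u_\infty,e\rangle}\nu\Big).
\]
Then $Y=u_{G,u_\infty}$ equals $u_\infty+\nu\xi e$. Its target $P$ stays in the segment $[u_\infty,b]$, and $P(T)=b$.

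On $S$ we have $\langle x-u_\infty,e\rangle\geq\ell\nu>2\nu$, so $S\subset Z(G)$. Also $Y(T)\in Z(G)$. By convexity $Z(F)$ contains the half-open segment $(u_\infty,b]$, and hence $Y(T)$. Let $u_\eps=u_{F+\eps^2G,a}$, with target $p_\eps$. It now suffices to prove that
\begin{equation}\label{parklimit}
u_\eps(T/\eps)\to Y(T),\qquad p_\eps(T/\eps)\to b\qquad\text{as }\eps\to0 .
\end{equation}

\emph{Proof of \eqref{parklimit}.} For small $\kappa>0$, the segment $K=[u_\infty+\kappa e,\,b+\kappa e]$ lies in $Z(F)$. Let $m$ be given by Lemma \ref{flat}, and let $t_1$ be so large that the energy of $u$ at $t_1$ is less than $m$. For small $\eps$, \eqref{continuity} and the monotonicity of the energy of $u_\eps$ give $F(u_\eps)\leq m$ on $[t_1,\infty)$. Set
\[
\zeta=P_\eps+\kappa e\in K,\qquad X=t^2F(u_\eps)+\frac{\lambda^2}2|p_\eps-\zeta|^2 .
\]
Using \eqref{pprime} for $p_\eps$ and for $P_\eps$, we find
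\begin{align*}
X'={}&t\big[2F(u_\eps)-\lambda\langle\nabla F(u_\eps),u_\eps-\zeta\rangle\big]\\
&-\lambda\eps^2t\,\langle\nabla G(u_\eps)-\nabla G(Y_\eps),\,p_\eps-\zeta\rangle .
\end{align*}
The bracket is nonpositive for $t\geq t_1$, by \eqref{flatineq}. Let
\[
\Theta(t)=\kappa^2+|u_\eps(t_1)-Y_\eps(t_1)|^2+\max_{[t_1,t]}X .
\]
Below, $C$ is independent of $\kappa$, $t_1$ and $\eps$. Clearly $|p_\eps-P_\eps|^2\leq C\Theta$. Subtracting the formulas \eqref{average} for $u_\eps$ and $Y_\eps$, we get $|u_\eps-Y_\eps|^2\leq C\Theta$ as well. Hence $X'\leq C\eps^2t\,\Theta$, and
\[
\Theta(t)\leq\Theta(t_1)+C\eps^2\int_{t_1}^ts\,\Theta(s)\,ds .
\]
Gronwall's lemma gives $\Theta(T/\eps)\leq C\Theta(t_1)$. As $\eps\to0$, both $Y_\eps(t_1)$ and $P_\eps(t_1)$ tend to $u_\infty$. By \eqref{continuity}, we conclude that
\begin{multline*}
\limsup_{\eps\to0}\big(|u_\eps(T/\eps)-Y(T)|^2+|p_\eps(T/\eps)-b|^2\big)\\
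\leq C\big(\kappa^2+|u(t_1)-u_\infty|^2+|p(t_1)-u_\infty|^2+t_1^2F(u(t_1))\big).
\end{multline*}
We let $t_1\to\infty$, using Lemma \ref{flat}, and then $\kappa\to0$.
\end{proof}

These lemmas provide one step of the construction.

\begin{proposition}\label{step}
Let $a$ be well placed in an open set $U\subset\R^2$. There is a coercive $G\in\cF$ such that
\begin{enumerate}
\item the compact set $\{G\leq G(a)\}$ is contained in $U$;
\item $|u_{G,a}(\tau)-u_{G,a}(\tau')|>1/2$ for some $0<\tau<\tau'$;
\item $u_{G,a}$ stops at a point that is well placed in $Z(G)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a bar through $a$ in $U$, and $\delta\in(0,1)$ such that its closed $5\delta$-neighborhood lies in $U$. After a translation, and possibly the reflection $q\mapsto-q$, we have $a=(0,\delta)$ and the bar is $I\times\{\delta\}$, with $[0,1]\subset I\subset[-1,2]$. Let
\[
R_j=\{(q,w):\operatorname{dist}(q,I)\leq j\delta,\ |w|\leq j\delta\},\qquad j=2,3 .
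\]
Then $R_3\subset U$. Choose a coercive $\Lambda\in\cF$ with $\Lambda=0$ on $R_2$ and $\Lambda\geq2$ outside $R_3$. A sum of four compositions of $\psi$ with affine functions, one for each side of $R_2$, has these properties.

Let $W$ be as in Lemma \ref{excursion}. On $[0,T_*]$ the solution $u_{W,a}$ stays in $R_2$, so it coincides there with $u_{W+\Lambda,a}$. Hence (2) holds for $W+\Lambda$, with $\tau'=T_*$ and $\tau$ small.

Since $W=0$ where $|w|\leq\eta(q+2)$, the bar $I\times\{0\}$ lies in $Z(W+\Lambda)$. Lemma \ref{parking} gives $\tilde G\in\cF$ such that $G=W+\Lambda+\eps^2\tilde G$ satisfies (3) for small $\eps$. By \eqref{continuity}, it also satisfies (2) for small $\eps$. Finally $G(a)<2$ for small $\eps$, and then $\{G\leq G(a)\}\subset R_3$.
\end{proof}

The last lemma allows us to put two steps one after the other.

\begin{lemma}\label{glue}
Let $F,G\in\cF$. Suppose that $u=u_{F,a}$ stops at $b$, and that $Y=u_{G,b}$, with target $P$, stays in a compact subset of $Z(F)$. Let $u_\eps=u_{F+\eps^2G,a}$, with target $p_\eps$. Then, for every $T>0$,
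\[
u_\eps(T/\eps)\to Y(T),\qquad p_\eps(T/\eps)\to P(T)\qquad\text{as }\eps\to0 .
\]
\end{lemma}

\begin{proof}
Choose $\sigma>0$ such that the $\sigma$-neighborhood of the range of $Y$ lies in $Z(F)$. For $0<t_1\leq t\leq T/\eps$, put
\[
d(t)=\max_{[t_1,t]}\max\big(|u_\eps-Y_\eps|,\,|p_\eps-P_\eps|\big).
\]
As long as $d<\sigma$ we have $\nabla F(u_\eps)=0$. Then \eqref{pprime} and \eqref{average} give
\[
d(t)\leq d(t_1)+C\eps^2\int_{t_1}^ts\,d(s)\,ds ,
\]
so that $d(t)\leq C_Td(t_1)$, with $C_T$ independent of $t_1$ and $\eps$. As $\eps\to0$, $d(t_1)$ tends to $\max(|u(t_1)-b|,|p(t_1)-b|)$, and this quantity tends to $0$ as $t_1\to\infty$. Thus, for $t_1$ large and then $\eps$ small, $C_Td(t_1)<\sigma$, and by continuity the bound holds up to $t=T/\eps$. We let $\eps\to0$ and then $t_1\to\infty$.
\end{proof}

\subsection{Proof of Theorem 2}

We construct functions $F_n\in\cF$ and times $s_j'>s_j\geq j$ such that $u_n=u_{F_n,0}$ has the following properties:
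\begin{enumerate}
\item[(a)] $u_n$ stops at a point $b_n$ that is well placed in $Z(F_n)$;
\item[(b)] $|u_n(s_j)-u_n(s_j')|>1/2$ for $0\leq j<n$.
\end{enumerate}
We start with $F_0=0$, for which $u_0\equiv0$.

Given $F_n$, we apply Proposition \ref{step} with $U=Z(F_n)$ and $a=b_n$. Call the resulting function $G_n$, and let $Y=u_{G_n,b_n}$, with target $P$. By (1), $Y$ stays in a compact subset of $Z(F_n)$, and $Z(G_n)\subset Z(F_n)$. We set
\[
F_{n+1}=F_n+\eps_n^2G_n,\qquad s_n=\tau/\eps_n,\qquad s_n'=\tau'/\eps_n ,
\]
so that $Z(F_{n+1})=Z(G_n)$. We claim that every sufficiently small $\eps_n$ is suitable.

By (3), there is $T$ such that $Y(T)\in Z(G_n)$ and $P(T)$ is well placed in $Z(G_n)$. These are open conditions, so Lemma \ref{glue} gives (a) for $u_{n+1}$. The same lemma and (2) give (b) for $j=n$. The inequalities (b) with $j<n$ persist by \eqref{continuity}. Decreasing $\eps_n$ further, we also arrange that $s_n\geq n$ and
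\[
\eps_n^2\Big(G_n(0)+\sum_{i=1}^{n+2}\|D^iG_n\|_\infty\Big)\leq2^{-n-1}L .
\]

The series $F=\sum_{n\geq0}\eps_n^2G_n$ then defines a smooth convex function with $L$-Lipschitz gradient. It is coercive, since $F\geq\eps_0^2G_0$. It vanishes on the intersection of the nested nonempty compact sets $\{F_n=0\}$, $n\geq1$. Moreover $\nabla F_n\to\nabla F$ uniformly. By \eqref{continuity} and (b), the solution $u=u_{F,0}$ satisfies
\[
|u(s_j)-u(s_j')|\geq1/2\qquad\text{for all }j .
\]
Since $s_j\to\infty$, it has no limit. \qed

\subsection{Proof of Corollary 1}

Theorem \ref{thm1} covers $r+\theta<2$. Theorem \ref{thm2} covers $r=\theta=1$ with $1<\alpha<3$. The remaining cases follow from known arguments, which we recall.

Let $r=\theta=1$ and $\alpha\geq3$. We argue as in \cite{JR,BFN}. The identities \eqref{average} and \eqref{SBCid} hold in $\cH$, for every minimizer $z$. The right side of \eqref{SBCid} is nonpositive, since now $\lambda\geq2$. So $p$ and $u$ are bounded, $F(u)\to0$, and the quantity differentiated in \eqref{SBCid} has a limit. Subtracting these quantities for two minimizers $z$ and $\tilde z$, we see that $\langle p,z-\tilde z\rangle$ converges. By \eqref{average}, so does $\langle u,z-\tilde z\rangle$, and we conclude as in Section 3.

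In all the other cases, either $r>1$ and $\theta\geq2-r$, or $r=1<\theta$, or $r=\theta=1\geq\alpha$. Direct integration shows that every positive solution of $\omega'=-\alpha t^{-\theta}\omega^r$ then satisfies $\omega\geq c/t$ for large $t$. As in \cite{CEG,HJ}, take a potential on $\R$ with a flat bottom, say $F(x)=\psi(x-1)+\psi(-x-1)$.

Suppose that $u'(t_1)<0$. As long as $u\geq-1$, comparison gives $-u'\geq\omega$, where $\omega(t_1)=-u'(t_1)$. Since $\omega$ is not integrable, $u(t_2)<-1$ for some $t_2\geq t_1$. Then $u'$ must become positive at a later time, for otherwise $u''\geq-F'(u(t_2))>0$ on $[t_2,\infty)$, which is incompatible with $u'\leq0$. By symmetry, a solution with $u'(t_0)\neq0$ crosses $[-1,1]$ infinitely many times. \qed

\section{Proof of Theorem 3}

\subsection{Preliminary results}

We keep the notation of Section 4.1. Replacing $F$ by $hF$ and $L$ by $hL$, we may assume $h=1$. The target of the sequence \eqref{algo} is
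\[
p_k=x_k+\frac{k-1}\lambda(x_k-x_{k-1}).
\]
With this variable the algorithm reads
\begin{equation}\label{algo2}
y_k=\frac{kx_k+\lambda p_k}{k+\lambda},\quad x_{k+1}=y_k-\nabla F(y_k),\quad p_{k+1}=p_k-\frac{k+\lambda}\lambda\nabla F(y_k).
\end{equation}
For fixed $k$, the points $x_k$ and $p_k$ depend continuously on $\nabla F$ in the uniform norm. This replaces \eqref{continuity}.

We say that the sequence stops at $b$ if $x_n\in Z(F)$ and $p_n=b\in Z(F)$ for some $n\geq1$. In that case \eqref{algo2} and the convexity of $Z(F)$ give, for $k\geq n$,
\[
p_k=b,\qquad x_{k+1}-b=\frac k{k+\lambda}(x_k-b).
\]
Thus $x_k\to b$. The discrete form of Lemma \ref{glue} is the following. The limit $Y$ in it is still a solution of the differential equation.

\begin{lemma}\label{glue2}
Let $F,G\in\cF$. Suppose that the sequence \eqref{algo} for $F$ stops at $b$, and that $Y=u_{G,b}$, with target $P$, stays in a compact subset of $Z(F)$. Let $(x_k^\eps,y_k^\eps,p_k^\eps)$ be the sequence for $F+\eps^2G$, with the same initial points. Then, for every $T>0$,
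\[
x^\eps_{\lfloor T/\eps\rfloor}\to Y(T),\qquad p^\eps_{\lfloor T/\eps\rfloor}\to P(T)\qquad\text{as }\eps\to0 .
\]
\end{lemma}

\begin{proof}
Take $\sigma$ as in the proof of Lemma \ref{glue}. For $1\leq k\leq T/\eps$, put
\[
Y_k=Y(\eps k),\qquad P_k=P(\eps k),\qquad d_k=\max\big(|x_k^\eps-Y_k|,\,|p_k^\eps-P_k|\big).
\]
The constants below depend only on $\alpha$, $G$ and $T$. Since $Y''$ is bounded and $|Y'(\eps k)|\leq C\eps k$,
\[
\frac{kY_k+\lambda P_k}{k+\lambda}=Y_k+\frac k{k+\lambda}\,\eps Y'(\eps k)=Y_{k+1}+O(\eps^2).
\]
Consequently
\begin{equation}\label{yk}
|y_k^\eps-Y_{k+1}|\leq d_k+C\eps^2,\qquad|y_k^\eps-Y_k|\leq d_k+C\eps .
\end{equation}
From \eqref{pprime} we also have
\[
P_{k+1}=P_k-\frac{\eps^2k}\lambda\nabla G(Y_k)+O(\eps^2).
\]

If $d_k\leq\sigma/2$ and $\eps$ is small, then $y_k^\eps\in Z(F)$ by \eqref{yk}. Only $\eps^2\nabla G(y_k^\eps)$ then contributes to \eqref{algo2}. Using \eqref{yk} and $\eps k\leq T$, we obtain
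\[
d_{k+1}\leq(1+C\eps)d_k+C\eps^2 .
\]
By induction, there is $C_T\geq1$ such that $d_k\leq C_T(d_n+\eps)$ for $n\leq k\leq T/\eps$, provided that $C_T(d_n+\eps)\leq\sigma/2$. For fixed $n$, $d_n$ tends to $\max(|x_n-b|,|p_n-b|)$ as $\eps\to0$, and this quantity tends to $0$ as $n\to\infty$. We let $\eps\to0$ and then $n\to\infty$.
\end{proof}

\subsection{Proof of Theorem 3}

We run the induction of Section 4.2, with $u_n$ replaced by the sequence \eqref{algo} for $F_n$ issued from $x_0=x_1=0$. For $F_0=0$ this sequence stops at $0$. If the sequence for $F_n$ stops at a well placed point $b_n$ of $Z(F_n)$, we take $G_n$, $\tau$ and $\tau'$ from Proposition \ref{step}, with $U=Z(F_n)$ and $a=b_n$. We set
\[
F_{n+1}=F_n+\eps_n^2G_n,\qquad s_n=\lfloor\tau/\eps_n\rfloor,\qquad s_n'=\lfloor\tau'/\eps_n\rfloor .
\]
For small $\eps_n$, Lemma \ref{glue2} gives (a) and the new inequality in (b). The earlier inequalities involve finitely many iterates, so they persist. We impose on $\eps_n$ the same smallness conditions as in Section 4.2.

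The function $F=\sum_{n\geq0}\eps_n^2G_n$ is smooth, convex and coercive, and its gradient is $L$-Lipschitz. Its iterates satisfy $|x_{s_j}-x_{s_j'}|\geq1/2$ for all $j$, and $s_j\to\infty$. Hence they do not converge. \qed

\end{document}
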